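# The $L^2$-Alexander Torsion of a Suspension Detects the Stretch Factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $L^2$-Alexander torsion of a fibred 3-manifold is known to be a monomial in $t$ on either side of the interval $[\lambda^{-1},\lambda]$, where $\lambda$ is the stretch factor of the monodromy. We determine the exact range: the monomial formula fails precisely for $\lambda^{-1/2}<t<\lambda^{1/2}$. So the torsion determines the stretch factor. We prove the corresponding result for every automorphism of a finitely generated free group. The same construction shows that the homological spectral radii of the lifts of a pseudo-Anosov map to finite covers have supremum at least $\sqrt\lambda$.

## 1 Introduction

The $L^2$-Alexander torsion of a suspension is a function of one positive variable. For small values of this variable it equals a dynamical $\zeta$-function, which is trivial. In this paper we find the point where this equality ends, and apply the method to the homology of finite covers.

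### Motivation

Let $\Sigma$ be a compact, connected, oriented surface with $\chi(\Sigma)<0$. Let $\varphi$ be an orientation-preserving homeomorphism of $\Sigma$, with suspension (or mapping torus) $M$. Let $\lambda$ be the largest stretch factor of a pseudo-Anosov piece of $\varphi$, or $1$ if there is none. Dubois, Friedl and Lück [DFL, Section 8] proved that the suitably normalised $L^2$-Alexander torsion of the fibration satisfies
$$\tau(t)=\max(1,t)^{|\chi(\Sigma)|}\tag{1.1}$$
for $t\notin[\lambda^{-1},\lambda]$. If $\varphi$ is pseudo-Anosov, then $\tau(1)=e^{\operatorname{vol}(M)/6\pi}>1$ by [LS], and $\tau$ is continuous by [Liu1]. So (1.1) breaks down at some threshold in $(1,\lambda]$. Ben Aribi [BA] studied this threshold for fibred knots, as the *monomiality limit*. As far as we know, it has not been computed for any hyperbolic manifold, and it was open whether $\tau$ determines $\lambda$.

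A parallel problem is how much of $\lambda$ can be seen in the homology of finite covers. Let $\lambda_{\mathrm{hom}}$ be the supremum of the spectral radii of $\tilde\varphi_*$ on $H_1(\tilde\Sigma;\mathbb C)$, over all lifts $\tilde\varphi$ of a pseudo-Anosov map $\varphi$ to finite covers $\tilde\Sigma$. Then $\lambda_{\mathrm{hom}}\le\lambda$. McMullen [McM] showed that this inequality can be strict, and conjectured that $\lambda_{\mathrm{hom}}>1$. This was proved by Liu [Liu2], and for surfaces with boundary by Hadari [Had]. Their theorems give no lower bound in terms of $\lambda$.

The torsion of suspensions also appears in the work of Hochs and Pirie [HP] on the equivariant Fried conjecture. They unfold the suspension of an isometry to a product with the real line, and express its equivariant torsion as a signed count of *$g$-periodic* flow curves, which satisfy $\gamma(n)=g\gamma(0)$. We use their term for the analogous curves of cellular maps of positive entropy, with $g$ ranging over $\pi_1(M)$. For $g=e$ there are no such curves in the universal cover, which explains (1.1) for small $t$. We will see that the curves with $g\ne e$ decide how long (1.1) persists.

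### Results

We prove that **(1.1) holds if, and only if, $t\notin(\lambda^{-1/2},\lambda^{1/2})$**. This follows from Theorem 2.4, which also covers all automorphisms of free groups. In Theorem 2.7 we prove that
$$\lambda_{\mathrm{hom}}\ge\sqrt\lambda.$$

There are about $\lambda^n$ flow curves of period $n$ through a given cell, and their group elements are distinct. So their signed sum has $\ell^2$-norm about $\lambda^{n/2}$. This quickly gives (1.1) outside the stated interval.

Most of the work goes into the converse. In Theorem 5.1 we construct a cohomology class on a finite cover which is non-negative on periodic flow curves. The curves on which it vanishes carry almost all of the entropy, and they all cross one edge of a free splitting. Their contribution to the torsion can then be computed by free probability.

Several ingredients come from earlier work. Liu [Liu2] and Hadari [Had] detect eigenvalues through faces of Fried's cone [Fr] in finite covers. Li and Wise [LW] obtain subgroups of nearly full growth by cutting along hyperplanes. Subsection 5.2 begins with a combination argument in the style of Gitik [Gi]. Dehn fillings of free-by-cyclic groups are used for separability in [DHKT].

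### Outline of this paper

Section 2 contains background and the statements of the results. In Section 3 we express the torsion through a graph of flow curves. Section 4 contains two lemmas on Dehn fillings. We construct the cohomology class in Section 5, and deduce the results in Section 6.

## 2 Preliminaries and Results

### 2.1 Determinants and Torsion

For a square matrix $B$ over a group ring $\mathbb CG$, let $\det_GB=\exp\operatorname{tr}_G\log|B|$ be its Fuglede–Kadison determinant. Let $\|B\|_2$ be the $\ell^2$-norm of all its coefficients.

The determinant is multiplicative, and the determinant of a block triangular matrix is the product of those of its diagonal blocks. It is unchanged when $G$ is enlarged, and is raised to the power $[G:G']$ on restriction to a finite index subgroup $G'$. If $B(w)$ is polynomial in $w\in\mathbb C$, then $\log\det_GB(w)$ is subharmonic. See [Br] and [Lü, Section 3.2].

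**Theorem 2.1** (Haagerup–Larsen). *Let $J$ be a group, $\langle a\rangle$ an infinite cyclic group, and $x\in\mathbb CJ$. Then $\det_{J*\langle a\rangle}(1-xa)>1$ if $\|x\|_2>1$.*

Indeed, by [HL, Theorem 4.4], the Brown measure $\nu$ of $xa$ is rotation invariant, and its support has outer radius $\|x\|_2$. The logarithm of the determinant is therefore $\int\log^+|w|\,d\nu(w)>0$.

Let $F$ be a free group of finite rank at least $2$, or the fundamental group of a closed oriented surface of genus at least $2$. For $\Phi\in\operatorname{Aut}(F)$, set
$$G=\langle F,T\mid T^{-1}gT=\Phi(g)\text{ for }g\in F\rangle.$$
The **height** $\psi\colon G\to\mathbb Z$ is the homomorphism with kernel $F$ and $\psi(T)=1$.

The **stretch factor** $\lambda(\Phi)\geq 1$ is the largest exponential growth factor of the length of a conjugacy class under iteration of $\Phi$. For surfaces it is the number $\lambda$ above [FLP]. For free groups it is the largest Perron–Frobenius eigenvalue of a stratum of a relative train track representative [BH, Le].

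Let $Y$ be a finite aspherical complex with $\pi_1(Y)=F$. Let $f\colon Y\to Y$ be a cellular map with a lift $\tilde f$ satisfying $\tilde f(gy)=\Phi(g)\tilde f(y)$. Then $G$ acts freely on $\tilde Y\times\mathbb Z$ by
$$g(y,n)=(\Phi^n(g)y,n),\qquad T(y,n)=(y,n+1).$$
This action commutes with $\hat f(y,n)=(\tilde f(y),n+1)$. Let $A_j$ be the matrix over $\mathbb ZG$ by which $\hat f$ acts on $j$-chains, in a basis of cells of $\tilde Y\times\{0\}$.

**Definition 2.2.** For $t>0$, set
$$\tau_\Phi(t)=\prod_j{\det}_G(1-tA_j)^{(-1)^{j+1}}.$$

By Lemma 3.2, these determinants are positive, and equal $1$ for small $t$. The chain complex of the universal cover of the suspension is the mapping cone of $1-A_*$. So $\tau_\Phi$ is the $L^2$-Alexander torsion of [DFL] for the class $\psi$. That invariant is defined up to a power of $t$, which is fixed here by the value near $0$. It is a simple homotopy invariant, and the Whitehead group of $G$ vanishes [Wa]. Hence $\tau_\Phi$ does not depend on $Y$ or $f$.

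### 2.2 Hyperbolic Groups

Let $H$ be a hyperbolic group with a word metric $d$. We write $|g|=d(e,g)$, and $(x|y)_v$ for the Gromov product, omitting $v$ when $v=e$. The following local-to-global principle is standard; see for example [Go, Section 3].

**Lemma 2.3.** *For every $C$ there are $D\ge1$ and $\ell>4D$ with the following property. Suppose that $y_1,\dots,y_r\in H$ satisfy $|y_i|\ge\ell$ and $(y_i^{-1}|y_{i+1})\le C$. Set $x_i=y_1\cdots y_i$. Then the broken geodesic through $x_0,\dots,x_r$ is within Hausdorff distance $D$ of any geodesic with the same endpoints, and*
$$d(x_i,x_k)\ge d(x_i,x_j)+d(x_j,x_k)-2D\qquad(i\le j\le k).$$
*In particular, $d(x_i,x_k)\ge\ell$ if $i<k$.*

A group is **cubulable** if it acts properly and cocompactly on a CAT(0) cube complex. In a cubulable hyperbolic group, every quasiconvex subgroup $Q$ is separable [Ag, HaW]. So the group is residually finite, and for every $R$ it has a finite index subgroup containing $Q$ in which distinct left cosets of $Q$ are more than $R$ apart.

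If $F_0$ and $F_0\rtimes\mathbb Z$ are both hyperbolic, possibly with torsion, then $F_0\rtimes\mathbb Z$ is cubulable. This is the main theorem of [DKM], which builds on [BW, HW].

### 2.3 Results

**Theorem 2.4.** *Let $\Phi\in\operatorname{Aut}(F)$ and $0<t\le1$. Then $\tau_\Phi(t)\ge1$, with equality if, and only if, $t\le\lambda(\Phi)^{-1/2}$.*

**Corollary 2.5.** *For a fibred 3-manifold as in the introduction, (1.1) holds if, and only if, $|\log t|\ge\frac12\log\lambda$.*

**Example 2.6.** The figure-eight knot has $\lambda=(3+\sqrt5)/2$. So its $L^2$-Alexander torsion differs from $\max(1,t)$ exactly for $(\sqrt5-1)/2<t<(\sqrt5+1)/2$.

**Theorem 2.7.** *Let $\varphi$ be an orientation-preserving pseudo-Anosov map of a compact oriented surface, possibly with boundary, with stretch factor $\lambda$. Then $\lambda_{\mathrm{hom}}\ge\sqrt\lambda$.*

These results are proved in Section 6. We do not know if the exponent $1/2$ in Theorem 2.7 is optimal.

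## 3 Torsion and Periodic Flow Curves

### 3.1 Flow Graphs

In this subsection, $G$ is any group with a homomorphism $\psi\colon G\to\mathbb Z$.

**Definition 3.1.** A **flow graph** is a directed graph $\mathcal D$ with a free $G$-action and finite quotient. Its arrows carry $G$-invariant signs. Its vertices carry integer heights $\psi(v)$, which increase by $1$ along each arrow and satisfy $\psi(gv)=\psi(g)+\psi(v)$.

We write $A$ for the signed adjacency operator of $\mathcal D$, and view it as a matrix over $\mathbb ZG$. Paths in $\mathcal D$ are always directed.

Suppose that $\zeta$ is an integer-valued function on the vertices whose increments along arrows are $G$-invariant. Let $|\omega|=1$, and multiply each arrow $v\to v'$ by $\omega^{\zeta(v')-\zeta(v)}$. This conjugates any weighted adjacency operator by a diagonal unitary, which preserves diagonal matrix coefficients. So it preserves determinants. We refer to this as **gauge invariance**.

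**Lemma 3.2.** *For $t>0$ we have $\det_G(1-tA)\ge1$. Equality holds if $t\limsup_n\|A^n\|_2^{1/n}\le1$.*

*Proof.* By gauge invariance for $\zeta=\psi$, the subharmonic function $\log\det_G(1-wA)$ is radial. It vanishes at $0$, so it is non-negative. Factorising $1-t^nA^n$ gives
$${\det}_G(1-tA)^n={\det}_G(1-t^nA^n).\tag{3.1}$$
If $A$ has $d$ rows, Jensen's inequality bounds the right side by $(1+t^n\|A^n\|_2)^d$. Now take $n$th roots and let $n\to\infty$. ∎

By (3.1), $\tau_{\Phi^n}(t^n)=\tau_\Phi(t)^n$. So in Theorem 2.4 we may replace $\Phi$ by a positive power.

Fix a vertex $o$ of height $0$, and consider the monoid
$$\Pi=\{g\in G:\text{there is a path from }o\text{ to }go\}.$$
In our examples $o$ is a cell, and a path from $o$ to $go$ gives a fixed point of $g^{-1}\hat f^{\psi(g)}$ in that cell. This is a $g$-periodic flow curve in the sense of [HP].

**Definition 3.3.** The flow graph is **admissible** if $\psi$ is surjective and the following hold.

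- **(A1)** The quotient $G\backslash\mathcal D$ is strongly connected, with Perron–Frobenius eigenvalue $\lambda>1$.
- **(A2)** There is at most one path between any two vertices.
- **(A3)** The group $G$ is finitely generated, torsion-free, and hyperbolic relative to finitely many subgroups $P_i\rtimes\langle T_i\rangle$, where $P_i\le\ker\psi$ is finitely generated and $\psi(T_i)=1$. It has arbitrarily long Dehn fillings $G/N$, with $N\le\ker\psi$, that are hyperbolic and cubulable. If there are no peripheral subgroups, this means that $G$ is hyperbolic and cubulable.
- **(A4)** There is a loxodromic element $\alpha\in\Pi$ with the following property. Let $\mathcal L$ be the bi-infinite path through the vertices $\alpha^jo$. If there is a path from $v$ to $\alpha^kv$ for some $k\ge1$, then $v\in\mathcal L$.

### 3.2 The Flow Graph of a Suspension

**Proposition 3.4.** *Suppose that $F$ is free, or that $\Phi$ is pseudo-Anosov. After replacing $\Phi$ by a power, we can choose $f\colon Y\to Y$ such that:*

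1. *$\dim Y\le2$, and $A_0$ and $A_2$ send each cell to a cell, up to sign;*
2. *$A_1$ is block triangular, and each diagonal block $A$ satisfies $\limsup_n\|A^n\|_2^{1/n}\le\lambda(\Phi)^{1/2}$;*
3. *if $\lambda(\Phi)>1$, then one diagonal block is the operator of an admissible flow graph with $\lambda=\lambda(\Phi)$.*

*Proof.* **Free groups.** The non-trivial maximal polynomially growing subgroups of $F$ fall into finitely many conjugacy classes. Representatives $P_i$ are finitely generated and form a malnormal family [Le]. After passing to a power, $\Phi$ preserves each of these classes, and is represented by a completely split relative train track map $f$. For such a map, the endpoints of indivisible periodic Nielsen paths are vertices [FH, Definition 4.7, Theorem 4.28].

As in [Cl], the strata put $A_1$ in block triangular form. Blocks of strata that are not exponentially growing are zero or monomial. For an exponentially growing stratum, let $\mathcal D$ have as vertices the edges of $\tilde Y\times\mathbb Z$ over this stratum. Draw a signed arrow $v\to v'$ whenever $\hat f(v)$ crosses $v'$.

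No edge of the stratum cancels when $\hat f^n(v)$ is tightened [BH, Lemma 5.8]. A tight path in a tree is embedded, so (A2) holds. Hence $\|A^n\|_2^2$ is the number of paths of length $n$ in $G\backslash\mathcal D$. This proves 1 and 2. If $\lambda(\Phi)>1$, choose a stratum with this eigenvalue, so that (A1) holds.

The group $G$ is hyperbolic relative to the suspensions $P_i\rtimes\langle T_i\rangle$ of the $P_i$; see [DL], and also [GL, Gh]. Choose deep characteristic finite index subgroups $N_i\le P_i$, and let $N$ be their normal closure in $F$. It is also their normal closure in $G$. The group $F$ is hyperbolic relative to the $P_i$ [Bo, Theorem 7.11]. By the Dehn filling theorem [GM, Os], $F/N$ is hyperbolic relative to finite groups, and $G/N$ is hyperbolic relative to virtually cyclic groups. So both are hyperbolic, and $G/N=(F/N)\rtimes\mathbb Z$ is cubulable. This proves (A3).

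For large $n$, the tightened path $\hat f^n(o)$ crosses two translates $\alpha_1o$ and $\alpha_2o$ in its interior, in the same direction. The axis of $\alpha_2\alpha_1^{-1}\in F$ is then legal in the stratum and crosses it, so this element grows exponentially. Hence $\alpha_1$ and $\alpha_2$ lie in no common parabolic subgroup. Therefore one of $\alpha_1$, $\alpha_2$ and $\alpha_1^j\alpha_2^j$, for large $j$, is loxodromic. Call it $\alpha$.

The map $\alpha^{-1}\hat f^{\psi(\alpha)}$ fixes a point $x$ in the interior of $o$. It has no other periodic point in $\tilde Y\times\{0\}$. Otherwise a periodic Nielsen path would start at $x$, and hence so would an indivisible one. Now a path from $v$ to $\alpha^kv$ extends to an $\alpha^k$-invariant line. Its vertex of height $0$ is an edge containing a periodic point of $\alpha^{-1}\hat f^{\psi(\alpha)}$, so it is $o$. By (A2), the line is $\mathcal L$. This proves (A4).

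**Closed surfaces.** Take a Markov partition for the pseudo-Anosov map, bounded by initial segments of separatrices [FLP, Exposés 9 and 10]. We use the usual train track associated with it. That is, we open the unstable segments into discs, one for each singularity, and collapse the stable segments of the remaining surface. This gives $Y$, with one edge for each rectangle and one 2-cell for each singularity. The induced map $f$ permutes the 2-cells, and $A_1$ is the signed transition operator of the lifted rectangles. So 1 and (A1) hold.

In the universal cover, a stable leaf and an unstable leaf meet at most once. This gives (A2), and hence 2. The group $G$ is hyperbolic by Thurston's hyperbolisation theorem, which gives (A3). Finally, let $\alpha$ correspond to a periodic point in the interior of the rectangle $o$. A lift of a pseudo-Anosov map to the universal cover has at most one fixed point, so (A4) follows as before. ∎

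## 4 Dehn Fillings

In Sections 4 and 5, $\mathcal D$ is an admissible flow graph. By (A1) and (A2), after replacing $\alpha$ by a power, there is $\beta\in\Pi\setminus\{\alpha\}$ with $\psi(\beta)=\psi(\alpha)$.

Choose representatives of height $0$ for the orbits of vertices, including $o$. Let $[v]\in G$ be the element that moves a representative to $v$. Fix a finite generating set of $G$ on which $|\psi|\le1$. We require it to contain generators of the peripheral subgroups, and the elements $[v]^{-1}[v']$ for all arrows $v\to v'$.

For a filling $H=G/N$ as in (A3), write $\bar g$ for the image of $g$, and $\bar v$ for the image of $[v]$. Since $\psi$ is 1-Lipschitz on $H$, *paths in $\mathcal D$ project to geodesics in $H$*. In particular,
$$|\bar g|=\psi(g)\qquad(g\in\Pi).\tag{4.1}$$

Let $Z_G$ and $Z_H$ be the cusped spaces of [GM], obtained by attaching combinatorial horoballs to the Cayley graphs. Group elements at cusped distance $E$ are at word distance at most $2^E$. We call a constant *uniform* if it does not depend on the filling. By [AGM, Theorem 2.1, Proposition 2.3], $Z_H$ is hyperbolic with a uniform constant for all long enough fillings. By the same theorem and properness of $Z_G$, for any given $R$, long enough fillings satisfy
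$$d_{Z_G}(x,nx)>R\quad\text{for all }n\in N\setminus\{e\}\text{ and all vertices }x\text{ of depth at most }R.\tag{4.2}$$

**Lemma 4.1.** *The following holds for all long enough fillings. For every $D$ there is $b$ such that, if both endpoints of a path in $\mathcal D$ project to within $D$ of a coset $h\langle\bar\alpha\rangle$, then all but its first and last $b$ arrows lie on $g\mathcal L$, for some $g$ with $\bar g=h$.*

*Proof.* We may assume that $h=e$. By (4.2) and the local-to-global principle, $j\mapsto\bar\alpha^j$ is a uniform quasigeodesic in $Z_H$. Nearest point projection to it contracts distant paths. So there are uniform constants $E_0$ and $C_0$ with the following property. If a path of length $l$ has its interior outside the $E_0$-neighbourhood of $\langle\bar\alpha\rangle$ in $Z_H$, then the projections $\bar\alpha^i,\bar\alpha^j$ of its endpoints satisfy $\psi(\alpha)|i-j|\le l/2+C_0$.

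Suppose that such a path comes from $\mathcal D$, and that its endpoints are within cusped distance $E$ of $\langle\bar\alpha\rangle$. Comparing heights gives $l\le l/2+C_0+2^{E+1}$. Apply this to the maximal excursions of the given path from the $E_0$-neighbourhood. An initial or final excursion has length bounded in terms of $D$, and all others have uniformly bounded length.

So the middle part of the path stays within a uniform word distance $C_1$ of $\langle\bar\alpha\rangle$. Write its vertices as $[v_i]=n_i\alpha^{j_i}e_i$, with $n_i\in N$ and $|e_i|\le C_1$. Heights show that $|j_{i+1}-j_i|\le2C_1+1$. So $n_i^{-1}n_{i+1}$ is conjugate to an element of uniformly bounded length, and is trivial by (4.2). Let $g$ be the common value of the $n_i$.

The vertices $g^{-1}v_i$ lie in a bounded number $b_0$ of $\langle\alpha\rangle$-orbits. By (A4), any $b_0+1$ consecutive ones include a vertex of $\mathcal L$. By (A2), the path lies on $g\mathcal L$ between its first and last visits to it. ∎

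For $K_0\le H$ and $D\ge0$, let $K_0(D)\le G$ be the subgroup of elements represented by words whose paths in $H$ stay within $D$ of $K_0$ and end in $K_0$. Let $\alpha^\pm\in\partial Z_G$ be the attracting and repelling points of $\alpha$.

**Lemma 4.2.** *The following holds for all long enough fillings. Let $K_0\le H$ be quasiconvex, and let $g\in G$ satisfy $d(\bar g\bar\alpha^j,K_0)\to\infty$ as $|j|\to\infty$. Then $g\alpha^+$ and $g\alpha^-$ lie outside the limit set of $K_0(D)$, for every $D$.*

*Proof.* Let $B_0$ be the set of vertices on geodesics of $Z_H$ from $e$ to the $D$-neighbourhood of $K_0$ in $H$. Let $B$ be the union of $B_0$ and all horoballs that meet it. The set $B_0$ and the horoballs are uniformly quasiconvex. So $B$ is $\eta$-quasiconvex for a uniform $\eta$.

Consider sequences in the preimage of $B$ in $Z_G$ with steps of length at most $2\eta+1$. Let $\tilde B$ be the set of vertices that can be reached from $e$ in this way. It contains $K_0(D)$. We claim that it is quasiconvex.

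Let $(x_i)$ be a shortest such sequence between two points. Fix a large uniform $R_0$, and suppose that $l=d_{Z_G}(x_i,x_j)\le R_0$. We show that $|i-j|\le l$.

- If $x_j$ has depth greater than $R_0$, then a geodesic from $x_i$ to $x_j$ lies in one horoball. This horoball is in the preimage of $B$, so $|i-j|\le l$.
- Otherwise, take a geodesic between the images of $x_i$ and $x_j$. Move its interior vertices by at most $\eta$ into $B$, and lift the resulting sequence from $x_i$. The lift has at most $l$ steps. It ends at a point $nx_j$, with $n\in N$, within $(2\eta+2)R_0$ of $x_j$. By (4.2), $n=e$, so again $|i-j|\le l$.

So $(x_i)$ is a local quasigeodesic, with constants independent of $R_0$. For $R_0$ large enough it is a global one, which proves the claim.

Suppose that $g\alpha^+$ is a limit point of $K_0(D)$; the other case is the same. By the claim, the points $\bar g\bar\alpha^j$ with $j\ge0$ stay boundedly close to $B$. If $\bar g\bar\alpha^j$ is close to a horoball containing $y\in B_0$, then the preceding part of this ray is close to the union of a geodesic $[e,y]\subseteq B_0$ and a geodesic joining two points of the horoball. The second geodesic is deep except near its endpoints, while the ray has depth $0$. So in all cases, infinitely many of the points $\bar g\bar\alpha^j$ are boundedly close to $B_0$.

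The subgroup $K_0$ is undistorted in $H$, and hence relatively quasiconvex [Hr, Theorem 1.5]. So points of $B_0$ of bounded depth are boundedly close to $K_0$. This contradicts the assumption on $g$. ∎

From now on we fix a filling $H$ as in (A3), for which both lemmas hold and $\bar\alpha\ne\bar\beta$.

## 5 Isolating Flow Curves

This section is devoted to the following theorem.

**Theorem 5.1.** *Let $1<\mu<\lambda$. For arbitrarily large $L$, there are a finite index subgroup $G'\le G$, a homomorphism $z\colon G'\to\mathbb Z$, and a finite set $X\subseteq\Pi\cap G'$ of elements of height $L$, such that:*

1. *$z\ge0$ on $\Pi\cap G'$, and its zero set there is the monoid generated by $X$;*
2. *$|X|\ge\mu^L$;*
3. *for $a\in X$ and $J=\langle Xa^{-1}\rangle$, we have $\langle X\rangle=J*\langle a\rangle$.*

Let $H$ act properly and cocompactly on a CAT(0) cube complex with base vertex $x_0$. As $\bar\alpha$ has infinite order, there is a half-space $\mathfrak h$ with $\bar\alpha^k\mathfrak h\subsetneq\mathfrak h$ for some $k\ge1$ [CS, Section 2]. Its stabiliser $S$ acts cocompactly on the bounding hyperplane, and so is quasiconvex.

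Set $u(g)=1$ if $gx_0\in\mathfrak h$, and $u(g)=0$ otherwise. The function $u$ is left $S$-invariant, and has the following properties.

- **(W1)** There is $D_0$ such that, if $u$ differs at the two ends of an edge of the Cayley graph, then both ends are within $D_0$ of $S$.
- **(W2)** We have $d(\bar\alpha^j,S)\to\infty$ as $|j|\to\infty$. For large $j$, $u(\bar\alpha^j)=1$ and $u(\bar\alpha^{-j})=0$.

### 5.1 A Subgroup of Large Entropy

**Proposition 5.2.** *Let $1<\mu_1<\lambda$. There are a quasiconvex subgroup $K_0\le H$ and $c\in\Pi$ such that:*

1. *$d(\bar\alpha^j,K_0)$ and $d(\bar c\bar\alpha^j,K_0)$ tend to infinity with $|j|$;*
2. *for infinitely many $n$, the set $\Pi_n=\{k\in G:\psi(k)=n,\ \bar k\in K_0,\ kc\in\Pi\}$ has at least $\mu_1^n$ elements.*

*Proof.* Let $\delta$ be the constant in the four-point condition for $H$. For some $j$ we have $d(\bar\alpha^j,\bar\beta\bar\alpha^{j-1})>6\delta$. Otherwise Lemma 4.1 would put a vertex $\beta\alpha^io$ on $g\mathcal L$ with $g\in N$. Then $\beta\alpha^i=g\alpha^{i+1}$, and so $\bar\beta=\bar\alpha$.

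By (A1), there is therefore $l_0$ with the following property. From any vertex $v$ there are two paths of the same length $l\le l_0$, whose endpoints satisfy $d(\bar v_1,\bar v_2)>6\delta$.

We use these paths to steer away from a left coset $W$ of $S$. By quasiconvexity there is $C_1\geq 0$ such that $(y|y')_{\bar v}\ge d(\bar v,W)-C_1$ for all $y,y'\in W$. Set $D_1=2l_0+C_1+D_0+1$, and suppose that $d(\bar v,W)\ge D_1$.

Fix $y\in W$. As $(\bar v_1|\bar v_2)_{\bar v}<l-3\delta$, there is $i$ with $(\bar v_i|y)_{\bar v}<l-2\delta$. Let $w$ lie on any continuation of the path to $v_i$. Then $(\bar v_i|\bar w)_{\bar v}=l$, and $(y'|y)_{\bar v}\ge l$ for all $y'\in W$. The four-point condition forces $(\bar w|y')_{\bar v}<l$. Hence
$$d(\bar w,W)\ge d(\bar v,W)+d(\bar v,\bar w)-2l_0.\tag{5.1}$$
By the triangle inequality, this also holds for $w$ between $v$ and $v_i$.

Let $R\ge2l_0$ be a large integer. Choose a finite index subgroup $H_1\supseteq S$ in which distinct cosets of $S$ are more than $2(R+D_1)$ apart. Call $v$ *safe* if $\bar v$ has distance at least $D_1$ from all these cosets. By (W2), some vertex $\alpha^jo$ with $j>0$ is safe if $R$ is large.

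At most one of the cosets comes within $R+D_1$ of a safe vertex $v$. Consider the paths of length $R$ from $v$ that begin by steering away from this coset, if there is one. By (5.1), they end at safe vertices and stay more than $D_0$ away from all the cosets. So they cross none of the hyperplanes $h\,\partial\mathfrak h$ with $h\in H_1$. By (A1), there are at least $\theta\lambda^R$ such paths, where $\theta>0$ does not depend on $R$ or $v$.

Choose $R$ with $\theta^{1/R}\lambda>\mu_1$, and let $G_1\le G$ be the preimage of $H_1$. The component of $o$ in $G_1\backslash\mathcal D$ is strongly connected, as it is a finite connected cover of a strongly connected graph. Its arrows that cross none of these hyperplanes form a subgraph of spectral radius greater than $\mu_1$. So some vertex of this subgraph is the base of at least $\mu_1^n$ closed paths of length $n$, for infinitely many $n$. Choose a lift $v$ of it that lies on a path from $o$ to $co$, with $c\in G_1$.

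The hyperplanes $h\,\partial\mathfrak h$ divide the vertices of the cube complex into convex regions, which are permuted by $H_1$. Let $K_0\le H_1$ be the stabiliser of the region containing $\bar vx_0$. It acts on this region with finitely many orbits, so it is quasiconvex.

Each of our closed paths lifts to a path from $v$ to $kv$ with $\bar k\in K_0$. The path $o\to v\to kv\to kco$ shows that $kc\in\Pi$. By (A2), the elements $k$ are distinct. This proves 2.

Let $g\in H_1$. The hyperplanes bounding the nested half-spaces $g\bar\alpha^{k'i}\mathfrak h$, for $i\in\mathbb Z$, belong to our family if $k'$ is sufficiently divisible. The number of them separating $g\bar\alpha^jx_0$ from the region tends to infinity with $|j|$. This proves 1. ∎

### 5.2 The Cohomology Class

Fix $\mu_1\in(\mu,\lambda)$, and take $K_0$ and $c$ from Proposition 5.2. In this subsection we work in $H$ and omit the bars.

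For $m\ge1$, set $p=\alpha^m$ and $q=c\alpha^m$. By (4.1), $(q^{-1}|p)=0$. By quasiconvexity, (W2) and Proposition 5.2, there is $C$, independent of $m$, such that
$$(p|s),\ (q^{-1}|s),\ (p^{-1}|k),\ (q|k)\le C\qquad(s\in S,\ k\in K_0).\tag{5.2}$$
Let $D$ and $\ell$ be given by Lemma 2.3. Choose finite index subgroups $S'\le S$ and $K_1\lhd K_0$ with no non-trivial elements shorter than $\ell$. Take $m$ so large that
$$|p|,|q|>\ell+C+D+D_0,\qquad u(p)=1,\qquad u(q^{-1})=0.$$
In Subsection 5.3 we impose further lower bounds on $m$. They do not depend on the choices that follow.

Take $n\ge\ell$ as in Proposition 5.2. Choose $k_0\in K_0$ of height $n$ such that at least $\mu_1^n/[K_0:K_1]$ elements of $\Pi_n$ map into $K_1k_0$. Set
$$L=\psi(pk_0q),\qquad K=K_1\cap\psi^{-1}(3L\mathbb Z),\qquad Q=\langle S',\ pKp^{-1},\ pk_0q\rangle.$$
We use the following five kinds of elements of $Q$, which we call **blocks**:

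- elements of $S'\setminus\{e\}$;
- *forward* blocks $pkq$, with $k\in Kk_0$;
- *backward* blocks $q^{-1}k^{-1}p^{-1}$, with $k\in Kk_0$;
- $pkp^{-1}$, with $k\in K\setminus\{e\}$;
- $q^{-1}kq$, with $k\in K\setminus\{e\}$.

A block is **good** if it is forward and has height $L$.

**Lemma 5.3.** *The subgroup $Q$ is quasiconvex, and $Q=S'*pKp^{-1}*\langle pk_0q\rangle$. Let $\xi_Q\colon Q\to\mathbb Z$ be the exponent sum of $pk_0q$. Then $L\xi_Q(g)\le|g|$, with equality only if $g$ is a product of good blocks.*

*Proof.* View the abstract free product as the fundamental group of a graph of groups with vertex groups $S'$ and $K$, joined by two edges with trivial groups. Its reduced words are the products of blocks with no two consecutive blocks in $S'$, and with no $p^{-1}p$ or $qq^{-1}$ at a junction.

Split such a word into the letters $p^{\pm1},q^{\pm1},k^{\pm1},s$. All letters have length at least $\ell$. For $k\in Kk_0$, this holds because $\psi(k)\in n+3L\mathbb Z$. By (5.2) and $(q^{-1}|p)=0$, Lemma 2.3 applies. So non-empty reduced words are non-trivial in $H$. Their broken geodesics stay boundedly close to $Q$, because $S'$ and $K$ have finite index in quasiconvex subgroups. Hence $Q$ is quasiconvex.

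A block $y$ that is not good satisfies $|y|-L\xi_Q(y)>4D$. Indeed, if $y$ is forward, then $|y|\ge|\psi(y)|\ge2L$ and $L\ge\ell$. Otherwise $\xi_Q(y)\le0$ and $|y|\ge\ell$. A product $y$ of good blocks satisfies $|y|\ge\psi(y)=L\xi_Q(y)$.

Now cut the reduced word for $g$ at both ends of every block that is not good. By Lemma 2.3, each cut costs at most $2D$. The inequality follows, and it is strict if some block is not good. ∎

**Proposition 5.4.** *There are a finite index subgroup $H'\supseteq Q$ of $H$ and a homomorphism $\xi\colon H'\to\mathbb Z$ extending $\xi_Q$, such that $L\xi(g)<|g|$ for all $g\in H'\setminus Q$.*

*Proof.* Suppose that the reduced word for $g\in Q$ begins with $y\in\{p,q^{-1}\}$. Every vertex $x$ of a geodesic from $g$ to $y$ satisfies
$$(x|y)\ge(g|y)\ge|y|-D>C+D_0.$$
By (5.2), $x$ is more than $D_0$ away from $S$. So $u(g)=u(y)$ by (W1). This value is $1$ if $y=p$, and $0$ if $y=q^{-1}$.

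For $x\in H$, define
$$U(x)=\sum_{S'g\in S'\backslash Q}\big(u(gx)-u(g)\big).$$
The sum is finite by (W1), and $U(gx)=U(g)+U(x)$ for $g\in Q$.

We claim that $U=\xi_Q$ on $Q$. Let $v_0$ be the vertex of the Bass–Serre tree fixed by $S'$. We have just seen that, for $g\notin S'$, the value $u(g)$ is determined by the first edge from $v_0$ towards $gv_0$. So $U$ vanishes on $S'$.

If $x$ is any other block, then $gv_0$ and $gxv_0$ are joined through a single vertex of the other type. So only the terms with $g\in S'$ or $gx\in S'$ can be non-zero. This gives $U(x)=u(x)-u(x^{-1})=\xi_Q(x)$, and proves the claim.

By (W1), there is $D_2$ such that $U$ changes only along edges in the $D_2$-neighbourhood of $Q$. By the claim and Lemma 5.3, there is $D_3>0$ such that
$$L\big(U(y)-U(x)\big)\le d(x,y)+D_3\tag{5.3}$$
for $x,y$ in this neighbourhood. Geodesics between such points stay within some distance $D_4\ge D_2$ of $Q$.

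Choose $H'\supseteq Q$ of finite index, in which distinct left cosets of $Q$ are more than $2D_3+2D_4$ apart. Set
$$\xi(g)=\sum_{hQ\in H'/Q}\big(U(h^{-1}g)-U(h^{-1})\big).$$
This is a finite sum, and it defines a homomorphism on $H'$.

Take a geodesic from $e$ to $g$, and suppose that it comes within $D_2$ of exactly $r$ cosets. For each of them, consider the segment between the first and last vertices within $D_2$ of it. These segments are more than $2D_3$ apart.

If $g\in Q$, then $r=1$ and $\xi(g)=U(g)$. Otherwise $r\ge2$, and the segments have total length less than $|g|-2(r-1)D_3$. By (5.3),
$$L\xi(g)<|g|-2(r-1)D_3+rD_3\le|g|.\qquad\blacksquare$$

### 5.3 Lifting to $G$

*Proof of Theorem 5.1.* We restore the bars. Let $G'$ be the preimage of $H'$, and set
$$z(g)=\psi(g)-L\xi(\bar g),\qquad X=\{g\in\Pi:\bar g\text{ is a good block}\}.$$
Then $z$ vanishes on $X$. By (4.1), Lemma 5.3 and Proposition 5.4, $z\ge0$ on $\Pi\cap G'$.

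Suppose that $g\in\Pi\cap G'$ and $z(g)=0$. Then $\bar g=y_1\cdots y_r$ is a product of good blocks. Set $x_i=y_1\cdots y_i$. Extend the path from $o$ to $go$ to a path from $\alpha^{-m}o$ to $g\alpha^mo$. By Lemma 2.3, its projection passes within $D+|\bar c|$ of $x_i\bar\alpha^{-m}$ and of $x_i\bar\alpha^m$, for $0\le i\le r$.

Apply Lemma 4.1 to the subpaths between these pairs of points. It gives an integer $b'$, independent of $m$ and $n$, with the following property. If $m>b'$, then the path passes through
$$g_i\alpha^{-(m-b')}o,\qquad g_io,\qquad g_i\alpha^{m-b'}o,$$
for some $g_i$ with $\bar g_i=x_i$. Comparing heights gives $g_0=e$ and $g_r=g$. Each $g_{i-1}^{-1}g_i$ lies in $X$, which proves 1.

For $g\in X$, we have also shown that $g=\alpha^{m-b'}g'\alpha^{m-b'}$ with $g'\in\Pi$. So
$$p^{-1}gq^{-1}=\alpha^{-b'}g'\alpha^{-b'}c^{-1}.$$
This element maps into $K_0$. The path of $g'$ in this word projects to a geodesic whose endpoints are boundedly close to $K_0$. By quasiconvexity, the element lies in $\tilde K=K_0(D')$, where $D'$ is independent of $m$ and $n$. Thus
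$$\alpha^{-m}X\alpha^m\subseteq\tilde K\,c\alpha^{2m}.\tag{5.4}$$

By Lemma 4.2, the points $\alpha^-$ and $c\alpha^+$ lie in the domain of discontinuity of $\tilde K$ in $\partial Z_G$. Their stabilisers in $\tilde K$ are finite, and hence trivial. They lie in different orbits: an element sending $\alpha^+$ to $\alpha^-$ would conjugate a positive power of $\alpha$ to a negative one, which heights forbid.

So there are neighbourhoods $V_-$ of $\alpha^-$ and $V_+$ of $c\alpha^+$ whose $\tilde K$-translates are all pairwise disjoint. For large $m$, the element $c\alpha^{2m}$ maps the complement of $V_-$ into $V_+$. The ping-pong lemma then gives
$$\langle\tilde K,c\alpha^{2m}\rangle=\tilde K*\langle c\alpha^{2m}\rangle.$$
We may replace the free generator by $kc\alpha^{2m}$, for any $k\in\tilde K$. Together with (5.4), this proves 3.

Finally, fix such an $m$. If $k\in\Pi_n$ and $\bar k\in K_1k_0$, then $\bar k\in Kk_0$, and so $\alpha^m(kc)\alpha^m\in X$. Hence $|X|\ge\mu_1^n/[K_0:K_1]$. As $L-n$ is constant, 2 holds for large $n$. ∎

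## 6 Detecting the Stretch Factor

### 6.1 Passing to the Isolated Curves

Take $G'$, $z$, $X$ and $L$ from Theorem 5.1. Let $\varepsilon(g)$ be the product of the signs along the path from $o$ to $go$. Set
$$y=\sum_{g\in X}\varepsilon(g)g=xa,\qquad\text{where } x\in\mathbb ZJ\text{ and }\|x\|_2^2=|X|.$$
We now view $A$ as a matrix over $\mathbb ZG'$. We write $\rho$ for the spectral radius of a complex matrix. It is continuous, and subharmonic in holomorphic families.

**Lemma 6.1.** *For $t>0$, we have $\det_{G'}(1-tA)\ge\det_{G'}(1-t^Ly)$. For every finite-dimensional representation $\pi$ of $G'$,*
$$\max_{|w|=1}\rho\big((\pi\otimes w^z)(A)\big)\ge\rho(\pi(y))^{1/L}.$$

*Proof.* Every diagonal block that we discard below has determinant at least $1$, by Lemma 3.2. Discarding blocks also cannot increase a spectral radius. So we first restrict to the part of $\mathcal D$ over the component of $o$ in $G'\backslash\mathcal D$, which is strongly connected. For a vertex $v$ there, set
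$$\zeta(v)=\min\{z(g):g\in G',\text{ and there is a path from }v\text{ to }go\}.$$
This is finite because $z\ge0$ on $\Pi\cap G'$. It is non-decreasing along arrows, and $\zeta(gv)=z(g)+\zeta(v)$ for $g\in G'$.

Let $A(w)$ be obtained by multiplying each arrow $v\to v'$ by $w^{\zeta(v')-\zeta(v)}$. It is polynomial in $w$. By gauge invariance, $\log\det_{G'}(1-tA(w))$ is radial. So its value at $1$ is at least its value at $0$. For $|w|=1$, the matrix $\pi(A(w))$ is conjugate to $(\pi\otimes w^z)(A)$. So the maximum in the statement is at least $\rho(\pi(A(0)))$.

The matrix $A(0)$ belongs to the subgraph of arrows on which $\zeta$ is constant. It is block triangular, with one block for each strongly connected component of the quotient of this subgraph by $G'$. Keep only the component $\mathcal C$ of $o$.

By Theorem 5.1 and (A2), the closed paths at $o$ in $\mathcal C$ are the concatenations of the paths of the elements of $X$. They visit $o$ exactly at the multiples of $L$. So $\mathcal C\setminus\{o\}$ contains no cycle, and the first return paths correspond to $X$. Elementary row and column operations therefore reduce $1-tA_{\mathcal C}$ to $\operatorname{diag}(1-t^Ly,1,\dots,1)$. Both statements follow. ∎

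### 6.2 The Torsion

*Proof of Theorem 2.4.* Write $\lambda=\lambda(\Phi)$. Suppose first that $F$ is free or that $\Phi$ is pseudo-Anosov, and apply Proposition 3.4. For $t\le1$, Lemma 3.2 shows that $A_0$ and $A_2$ contribute trivially. So $\tau_\Phi(t)$ is the product of the determinants $\det_G(1-tA)$ over the diagonal blocks $A$ of $A_1$. Each factor is at least $1$, and equals $1$ if $t\le\lambda^{-1/2}$.

Now let $\lambda^{-1/2}<t\le1$, and choose $\mu$ with $t^{-2}<\mu<\lambda$. Apply Theorem 5.1 to the admissible block $A$. Then $\|t^Lx\|_2\ge(t^2\mu)^{L/2}>1$. By Lemma 6.1 and Theorem 2.1,
$$\tau_\Phi(t)^{[G:G']}\ge{\det}_{G'}(1-tA)\ge{\det}_{J*\langle a\rangle}(1-t^Lxa)>1.$$

It remains to consider a closed surface and a map that is not pseudo-Anosov. After passing to a power, the map fixes a non-empty system of disjoint, essential, non-parallel curves pointwise, and preserves the complementary pieces. Choose $f$ to respect this decomposition. Then the $A_j$ are block triangular, and each circle contributes the factor $1$. So $\tau_\Phi$ is the product of the torsions of the pieces. The pieces have non-abelian free fundamental groups, and $\lambda$ is the largest of their stretch factors. The result follows from the free case. ∎

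*Proof of Corollary 2.5.* For $t\le1$ this is Theorem 2.4. The inverse monodromy has the same suspension and stretch factor, and the class $-\psi$. So $\tau_\Phi(t)=t^r\tau_{\Phi^{-1}}(t^{-1})$ for some $r$. As (1.1) holds for large $t$, we have $r=|\chi(\Sigma)|$. Now apply Theorem 2.4 to $\Phi^{-1}$. ∎

### 6.3 Homological Eigenvalues

The next lemma replaces Theorem 2.1 for finite quotients.

**Lemma 6.2.** *Let $J$ be residually finite. Let $x\in\mathbb ZJ$ have $m\ge32$ non-zero coefficients, all equal to $\pm1$. Then $J*\langle a\rangle$ has a representation $\pi$ with finite image such that $\rho(\pi(xa))\ge\sqrt m/9$.*

*Proof.* Let $\Omega$ be a finite quotient of $J$ into which the support of $x$ injects, and let $J$ act on $\mathbb C^\Omega$ by translation. Choose $v\in\mathbb C^\Omega$ with independent entries, equal to $1$ and $-1$ with probability $1/64$ each, and to $0$ otherwise.

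Every entry $W$ of $xv$ satisfies $\mathbb EW^2=m/32$ and $\mathbb EW^4\le4(m/32)^2$. By the Paley–Zygmund inequality, $|W|\ge\sqrt m/8$ with probability at least $1/16$. An entry of $v$ is non-zero with probability $1/32$. So for some $v$, the number of entries of $xv$ of modulus at least $\sqrt m/8$ ex?eeds the number of non-zero entries of $v$. In particular, $v\ne0$.

Hence there are a permutation matrix $P$ and a diagonal matrix $\Delta$ with $\|\Delta\|\le1$ such that
$$\Delta Pxv=\tfrac{\sqrt m}{8}\,v.$$
By the maximum principle in each diagonal entry, $\rho(\Delta Px)\ge\sqrt m/8$ for some unitary diagonal $\Delta$. Perturb its entries to roots of unity, and set $\pi(a)=\Delta P$. The image of $\pi$ then lies in a finite group of monomial matrices. ∎

*Proof of Theorem 2.7.* Let $\Phi$ be an automorphism induced by $\varphi$. We will find the required eigenvalues on the homology of characteristic finite index subgroups of $F$. So we may replace $\Phi$ by a power and apply Proposition 3.4. Let $1<\mu<\lambda$, and apply Theorem 5.1 with $L$ so large that $\mu^L>81$.

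The group $G$ is the fundamental group of a finite volume hyperbolic 3-manifold. So all its finitely generated subgroups are separable [Ag, Wi]. Let $\pi_0$ be the representation of $\langle X\rangle=J*\langle a\rangle$ given by Lemma 6.2. Its kernel is finitely generated, and has finite index in $\langle X\rangle$. Hence some finite index normal subgroup of $G'$ meets $\langle X\rangle$ inside this kernel.

Let $\pi$ be the regular representation of the corresponding quotient of $G'$. Its restriction to $\langle X\rangle$ contains every irreducible constituent of $\pi_0$. So $\rho(\pi(y))\ge\mu^{L/2}/9$. Take any $r$ with $1<r<9^{-1/L}\sqrt\mu$. By Lemma 6.1 and continuity, there is a root of unity $w$ such that
$$\rho\big((\pi\otimes w^z)(A)\big)>r.$$

The representation $\pi\otimes w^z$ has finite image. So it is trivial on a subgroup $G''=F''\rtimes\langle T^k\rangle\le G'$, where $F''$ is characteristic and of finite index in $F$. Its irreducible constituents occur in $\mathbb C[G''\backslash G']$. As $A$ is a diagonal block of $A_1$, the map $\hat f$ has an eigenvalue of modulus greater than $r$ on the 1-chains of
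$$G''\backslash(\tilde Y\times\mathbb Z)=(F''\backslash\tilde Y)\times\mathbb Z/k\mathbb Z.$$

By Proposition 3.4, its eigenvalues on 0-chains and 2-chains have modulus at most $1$. So this eigenvalue occurs on first homology. There $\hat f$ acts as the tensor product of a cyclic shift and the action of $\Phi$ on $H_1(F'';\mathbb C)$. The latter therefore has spectral radius greater than $r$. Letting $L\to\infty$ and $\mu\to\lambda$, we can take $r$ arbitrarily close to $\sqrt\lambda$. ∎
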